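# Poincaré inequalities on $\mathbb R^n$ with prescribed Hausdorff and analytic dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$, $k\ge1$ and $Q>\max(n,k+1)$. We construct an Ahlfors $Q$-regular geodesic metric on $\mathbb R^n$ that satisfies a $(1,1)$-Poincaré inequality and has analytic dimension $k$. All its weak tangents are homeomorphic to $\mathbb R^n$. Conversely, for such a space $Q<k+1$ forces $Q=k=n$. For $n\ge 3$ this answers questions of Kleiner–Schioppa and David–Kleiner, and determines the possible triples $(n,k,Q)$ except for the endpoint $Q=k+1>n$. We also construct PI spaces of Assouad–Nagata dimension one and arbitrary analytic dimension.

## 1. Introduction

A *PI space* is a complete doubling metric measure space satisfying a $(1,p)$-Poincaré inequality for some $p<\infty$. By Cheeger's theorem [Ch], it has charts in which Lipschitz functions are differentiable almost everywhere. The largest dimension of a chart is its *analytic dimension*. A *weak tangent* of $X$ is a pointed Gromov–Hausdorff limit of $(X,d/r_i,x_i)$ with $r_i\to0$. A space is *linearly locally contractible* (LLC) if each ball $B(x,r)$ contracts inside $B(x,Cr)$.

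Kleiner and Schioppa [KS, Question 1.3] asked which analytic and Hausdorff dimensions are possible for a PI space which, together with all limits of its rescalings, is homeomorphic to $\mathbb R^n$. David and Kleiner [DK] asked a similar question. They pointed out that for $n=3$ it was unknown whether such a space could be Ahlfors $100$-regular, or have analytic dimension $100$, or have analytic dimension $1$. The first and third possibilities are still listed as open in [EM, Questions 1.1 and 1.2], even without the condition on limits.

The best previous results are the following.

* Ahlfors $n$-regular LLC $n$-manifolds satisfy a Poincaré inequality (Semmes [Se]) and are rectifiable (David [Da]).
* For $n=2$ the analytic dimension is at most $2$ [DK].
* Analytic dimension $1$ occurs in every topological dimension [KS], but those examples are not manifolds.
* Going beyond Carnot groups, Eriksson-Bique and Le Donne [EL] constructed Ahlfors $Q$-regular examples on $\mathbb R^n$, $n\geq 3$, of analytic dimension $2$ for $n<Q\le n(n-1)/2+1$. For $n=3$ this means $Q\le4$. Their examples with larger $Q$ are not Ahlfors regular.

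**Theorem A.** *Let $n\ge3$ and $k\ge1$ be integers and let $Q>\max(n,k+1)$. There are a complete geodesic metric on $\mathbb R^n$, inducing the usual topology, and a measure such that:*

1. *the space is Ahlfors $Q$-regular, is LLC, and satisfies a $(1,1)$-Poincaré inequality;*
2. *every chart has dimension $k$;*
3. *every pointed Gromov–Hausdorff limit of rescalings is homeomorphic to $\mathbb R^n$ and again satisfies 1 and 2.*

So all three possibilities raised in [DK] occur. The threshold $k+1$ comes from a new obstruction.

**Theorem B.** *Let an Ahlfors $Q$-regular PI space have a chart of dimension $k>Q-1$. At almost every point of the chart, every tangent has topological dimension $k$. If one of these tangents is a manifold, then $Q=k$.*

**Corollary C.** *Let $n\ge3$, and exclude the case $Q=k+1>n$. An Ahlfors $Q$-regular LLC PI space of analytic dimension $k$ which, together with all its weak tangents, is homeomorphic to $\mathbb R^n$ exists if and only if*
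$$Q=k=n\qquad\text{or}\qquad Q>\max(n,k+1).$$

A simpler form of the construction answers [KS, Question 1.2].

**Theorem D.** *For every $k\ge1$ and $Q>k+1$ there is a complete geodesic Ahlfors $Q$-regular space with a $(1,1)$-Poincaré inequality, analytic dimension $k$, and Assouad–Nagata dimension $1$.*

We do not settle the case $n=2$ or the endpoint $Q=k+1>n$.

**Method.** We build a tower of triangulated manifolds. Each carries a discrete version of $k$ measure-preserving flows, namely $k$ permutations of a net that cover the unit translations of $\mathbb Z^k$. To refine a stage we first design the new permutations. We then realize their graph in a manifold by attaching cancelling handles inside small balls, which requires $n\ge3$. Two estimates, Lemmas 4.1 and 4.2, stop constants from accumulating over the scales.

The flexibility of manifolds of dimension at least three is familiar from Ferry–Okun [FO]. Constructions related to Section 2 appear in Freedman–Hastings [FH] and in [GH]. Lemma 2.1 uses Valiant's random routing [Va].

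## 2. Building graphs and manifolds

Consider two moves on graphs.

* (I) Add a new vertex and join it to one old vertex.
* (II) Join two vertices that have a common neighbour. These three vertices form the *triangle* of the move.

A graph is *built from* $G$ if it is obtained from $G$ by finitely many moves. It is *constructible* if it is built from a single vertex. Moves (I) can be done first, so a constructible graph can be built from any of its vertices.

We use two observations repeatedly.

*Closing a path.* The ends of a simple path can be joined by moves (II) between its vertices, raising each degree by at most $2$. Use the zigzag triangulation of a polygon.

*Ladders.* Call edges $xy$ and $x'y'$ parallel if $x,x'$ are equal or adjacent, and so are $y,y'$. Suppose a family of prospective edges is connected under this relation and one member is present. Then moves (II) add all the others, together with diagonals $xy'$.

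On $\mathbb Z/b$, the *binary graph* has the edges $\{x,x+2^i\}$ with $2^i<b$. Expanding $t$ in binary and averaging $\sum_x|v(x+t)-v(x)|$ over $t$ gives
$$\sum_x|v(x)-\operatorname{mean}v|\le\sum_{x,i}|v(x+2^i)-v(x)|.\tag{2.1}$$

**Lemma 2.1.** *Let $G_0,G_1$ be graphs of degree at most $\Delta$ on the same $b$ vertices, with $G_0$ connected. Then moves (II) turn $G_0$ into a graph that contains $G_1$ and has degree $O(\Delta\log^2 2b)$.*

*Proof.* Order the vertices cyclically by a depth-first search of a spanning tree. The tree paths between consecutive vertices use each edge twice, so closing them raises degrees by $O(\Delta)$. Identify the resulting cycle with $\mathbb Z/b$ and add the binary graph by moves (II).

For each edge $xy$ of $G_1$, independently choose a uniform $t\in\mathbb Z/b$. Join $x$ to $t$ by adding the binary digits of $t-x$ one at a time, and do the same for $y$. After $i$ digits, the displacement has a law independent of the starting point. So, for fixed $i$ and $v$, the number of edges whose routes reach $v$ after $i$ digits is a sum of independent indicators with mean at most $\Delta$. By Chernoff's bound, for some choice all these numbers are $O(\Delta+\log b)$. Close a simple path from $x$ to $y$ inside each route. ∎

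**Lemma 2.2.** *Let $B$ be a triangulated PL $n$-ball, $n\ge3$, with dual graph $B^*$. Let $H$ be built from a subgraph $G\subset B^*$. Suppose the vertex degrees of $B$ and $H$ are at most $\Delta$.*

*Then $B$ can be altered, only inside the open simplices and open facets corresponding to vertices and edges of $G$, to give a triangulated PL ball $B'$ with vertex degrees at most $C(n,\Delta)$. There is a $C(n,\Delta)$-quasi-isometry $B'\to B^*\cup H$ that sends each unaltered point to a simplex of $B$ containing it.*

*Proof.* Each old vertex is an $n$-simplex. For each new vertex take an $n$-sphere. For each new edge, remove a small ball from each of the two corresponding pieces and attach a tube $S^{n-1}\times[0,1]$, respecting orientations.

For each move (II), choose a simple closed curve that runs once around its triangle, through the corresponding pieces, tubes and facets. Since $n\ge3$, the curves can be chosen disjoint. Replace a thin neighbourhood $S^1\times D^{n-1}$ of each curve by $D^2\times S^{n-2}$.

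To identify the result, perform these operations in the order of the moves. A move (I) is a connected sum with a sphere. A move (II) is the surgery given by a $1$-handle and a $2$-handle whose attaching circle meets the belt sphere of the $1$-handle transversally once. Such handles cancel [RS, Chapter 6]. So the result is a ball.

Each piece meets boundedly many tubes and curves. Let the curves and their neighbourhoods cross each facet and tube in a standard way. Each piece, with its arcs and their neighbourhoods, can then be taken from a finite list of triangulated models. The neighbourhood of each curve has boundedly many simplices. Hence the triangulation of its boundary extends over $D^2\times S^{n-2}$ with boundedly many simplices. This bounds the degrees.

Removing the curve neighbourhoods disconnects no piece, tube or facet. Each inserted $D^2\times S^{n-2}$ meets only the pieces and tubes of its triangle. This gives the quasi-isometry. ∎

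## 3. The refinement step

### 3.1. Statement

Fix $n,k,Q$ as in Theorem A. Put $m=\max(n-k,1)$ and $\varepsilon=(Q-k-m)/2>0$. Norms of vectors are sup norms, and $[T]=\{1,\dots,T\}$. Simplicial complexes carry the path metric in which simplices are regular with unit edges.

The $L$-fold *edgewise subdivision* cuts the ordered simplex $\{1\ge x_1\ge\dots\ge x_n\ge0\}$ along the hyperplanes $x_i\in\mathbb Z/L$ and $x_i-x_j\in\mathbb Z/L$. Once the vertices of a complex are ordered, these subdivisions fit together. The subdivision is *tidy*: a small simplex with the same dimension as the smallest face containing it lies in only one small $n$-simplex. Indeed, none of these hyperplanes that contains a face cuts the simplex.

Let $D,A$ be constants. A *stage* consists of a connected triangulated PL $n$-manifold $M$ without boundary, a set $N$ of *markers* located at points of $M$, a map $\phi:N\to\mathbb Z^k$, and permutations $\sigma_1,\dots,\sigma_k$ of $N$. We require:

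* (S1) Each $i$-simplex lies in at most $D^{n-i}$ simplices of dimension $n$.
* (S2) Every point is within $A$ of a marker, and every unit ball contains at most $A$ markers.
* (S3) $|\phi(x)-\phi(y)|\le A(1+d(x,y))$.
* (S4) $\phi(\sigma_ix)=\phi(x)+e_i$ and $d(x,\sigma_ix)\le A$.

The permutations need not commute.

The scale ratio $\Lambda$ will be a large power of $2$. Put $S=\lceil\log\Lambda\rceil$. Constants $C$ depend only on $n,k,Q,D,A$, and $\Theta$ denotes any bound of the form $S^C$. A bound is *universal* if it depends only on $n,k$ and does not use the values of $D,A$.

**Proposition 3.1.** *There are $D,A$, depending only on $n,k$, such that a stage exists and the following holds. Let $b\ge1$, let $\Lambda$ be large in terms of $n,k,Q,b$, and let $W\in[\Lambda^{m+\varepsilon},\Lambda^Q]$ be an integer. For every stage there are a stage $(M',N',\phi',\sigma')$ and maps $f:M'\to M$ and $\operatorname{par}:N'\to N$ with these properties.*

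*(a) The map $f$ is a proper $\frac12$-Lipschitz surjection with contractible fibres. It is simplicial between the barycentric subdivisions of $M'$ and of a $q(n)$-fold edgewise subdivision of $M$.*

*(b) The map $\operatorname{par}$ is exactly $\kappa W$-to-one, where $\kappa\in[\Lambda^k,\Theta\Lambda^k]$ is independent of $W$ and of the stage. Also*
$$d(f(x),\operatorname{par}x)\le C,\qquad|\phi'(x)-\Lambda\phi(\operatorname{par}x)|\le C\Lambda.$$

*(c) If $x_0,\dots,x_l\in N'$ and $d'(x_{r-1},x_r)\le b$ for all $r$, then*
$$d(\operatorname{par}x_0,\operatorname{par}x_l)\le C+\frac C\Lambda\sum_{r=1}^l\bigl(1+|\phi'(x_r)-\phi'(x_{r-1})|\bigr).$$

It is essential that $C$ does not depend on $b$ or $\Lambda$. The rest of this section proves the proposition.

### 3.2. Particles

Let $\mathcal C$ be the $q$-fold edgewise subdivision of $M$, with $q=q(n)$ chosen in §3.6. Call its $n$-simplices *chambers* and its $(n-1)$-simplices *walls*. Write $o_c,o_\tau$ for their barycentres. Let $\Gamma$ be the graph formed by the segments $[o_\tau,o_c]$ with $\tau\subset c$.

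Replace each marker by a fixed bounded number of copies, called *owners*. The map $\phi$ and the permutations $\sigma_i$ extend to owners copy by copy. Give each owner $w$ a *home* $h(w)$, which is a wall barycentre within $A+1$ of its marker. Do this so that every wall barycentre is a home. For each chamber $c$, choose an owner $w_c$ with $h(w_c)\in c$.

For $a\in\{-5,\dots,5\}^k$, put $\sigma^a=\sigma_1^{a_1}\cdots\sigma_k^{a_k}$. Choose a path $\gamma_{w,a}:[0,1]\to\Gamma$ equal to $h(w)$ on $[0,\frac13]$ and to $h(\sigma^aw)$ on $[\frac23,1]$. In between, it follows at constant speed an edge path that covers all edges in the two chambers at $h(w)$. The lengths can be bounded by a constant $C_0\ge A+1$.

Colour the vertices of $\mathcal C$ with boundedly many colours, distinct on each chamber. At a vertex, let $\Phi$ be $\phi$ of a nearest marker plus a fixed generic vector depending on the colour. Extend $\Phi$ affinely over the chambers. It has maximal rank on each chamber, and its linear part takes finitely many possible values. So we can complete it to uniformly bi-Lipschitz affine embeddings
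$$\iota_c=(\Phi,\Psi_c):c\to\mathbb R^k\times\mathbb R^m,$$
with finitely many possibilities for $\iota_c-(\phi(w_c),0)$.

Fix an integer $R\ge100$ such that
$$|\iota_c-(\phi(w_c),0)|\le \tfrac R{10},\qquad|\phi(w)-\phi(w')|\le \tfrac R{10}\ \text{ whenever }d(h(w),h(w'))\le20C_0.\tag{3.1}$$
For $t\in\mathbb R^k$, write $|t|_w=|t-\phi(w)|$.

Let $\square_c\subset\mathbb R^{k+m}$ be the cube of radius $R$ about $(\phi(w_c),0)$. Let $\square_c'$ be its $k$-face on which the last $m$ coordinates equal $R$. Join $\iota_c(h(w_c))$ to $\square'_c$ by a polygonal arc $\alpha_c\subset\square_c$. Choose the arc to meet $\iota_c(c)$ only at its start and to have no segment parallel to $\{0\}\times\mathbb R^m$.

Since $c$ is convex, Lipschitz extension gives a map $\pi_c:\mathbb R^{k+m}\to c$ with $\pi_c\iota_c=\mathrm{id}$ that equals $h(w_c)$ on $\alpha_c$ and outside the interior of $\square_c$. There are finitely many configurations, so all these choices are uniform.

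Let $\psi$ be the indicator of $\{|t|\le R+\frac52\}$, smoothly mollified at radius $\frac12$. It equals $1$ for $|t|\le R+2$ and $0$ for $|t|\ge R+3$. Its integer translates sum to $(2R+5)^k$. Put $K=11^k+3$. Round the numbers $KW\psi(z/\Lambda)$, $z\in\mathbb Z^k$, up or down to integers $\nu(z)$, preserving the sum over each coset of $\Lambda\mathbb Z^k$.

Over each $z\in\mathbb Z^k$, the owner $w$ has $\nu(z-\Lambda\phi(w))$ *particles*. Let $P$ be the set of all particles. We give each particle $x$ a *position* $\rho(x)\in M$. Put $t=z/\Lambda$. When $|t|_w\le R+2$, some of the $KW$ particles of $w$ fill the numbered slots of the following devices.

* **Hoses.** For each $a$ there is a hose $(w,a)$ with slots $s\in[W]$. Slot $s$ has position
$$\gamma_{w,a}\bigl(\min\{s/W,\ 2/3,\ (R+1-|t|_w)_+\}\bigr).$$
* **Ferries.** For each of the two edges $[h(w),o_c]$ there is a ferry with $W$ slots. All lie at the fraction $\min\{\lambda(t_1),(R-|t|_w)_+\}$ of the way from $h(w)$ to $o_c$. Here $\lambda$ is $6$-periodic, equals $0$ on $[-1,1]$ and $1$ on $[2,4]$, and is linear in between.
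* **Couriers.** If $w=w_c$, there is one slot for each $s\in\mathbb Z^m$ with $|s|\le R\Lambda$. It has position $\pi_c(t,s/\Lambda)$.

There are enough particles because $\Lambda^m=o(W)$. Every other particle is at its owner's home. Note that all particles of $w$ are at home when $|t|_w\ge R+1$.

Hoses will carry mass between owners. Ferries will give the Poincaré inequality. Couriers ensure that the flows pass near every point of $M$.

### 3.3. The permutations

We first find integer fluxes $F^i_{v,a}(z)$, for $v\in\mathbb Z^k$, that vanish unless $|z/\Lambda-v|\le R$ and satisfy
$$\nu(z+e_i-\Lambda v)-\nu(z-\Lambda v)=\sum_a\bigl(F^i_{v-a,a}(z)-F^i_{v,a}(z)\bigr),\tag{3.2}$$
$$F^i_{v,a}(z)=\frac W\Lambda\,\eta^i_{v,a}(z/\Lambda)+O(1+W/\Lambda^2).\tag{3.3}$$
Here the functions $\eta^i_{v,a}$ are uniformly bounded and Lipschitz.

As a function of $v$, the left side of (3.2) has sum zero. If $v_0\in\mathbb Z^k$ and $|z/\Lambda-v_0|<1$, it is supported in the lattice cube of radius $R+4$ about $v_0$. Fix a spanning tree of this cube whose edges have the form $(v,v+a)$, with $|v-v_0|\le R-1$ and $|a|\le5$. On this tree (3.2) has a unique solution, which is linear in the left side.

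Average these solutions over $v_0$, using a Lipschitz partition of unity in $z/\Lambda$. Taylor expansion of $\psi$ gives (3.3). Finally, the integrality theorem for flows lets us round each edge value up or down while preserving the integer divergence (3.2).

Now define a bijection $\tilde\sigma_i$ from the particles over $z$ to those over $z+e_i$. For each owner with $|z/\Lambda|_w\le R+\frac32$:

* keep the ferry and courier slots fixed;
* send slot $s$ of hose $(w,a)$ to slot $s+F^i_{\phi(w),a}(z)$, if that slot exists.

Call the particles still unmatched, on either side, *loose*. Assign a loose particle at the far end of one of these hoses $(w,a)$ to $\sigma^aw$. Assign every other loose particle to its owner. Each is at the home of the owner to which it is assigned.

Since $\sigma^a$ is a bijection, (3.2) says that each owner is assigned equally many loose particles over $z$ and over $z+e_i$. Match these arbitrarily. This defines permutations $\tilde\sigma_i$ of $P$ that change positions by at most $C/\Lambda$.

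**Lemma 3.2.** *If $y$ is obtained from $x$ by at most $S$ applications of the $\tilde\sigma_i^{\pm1}$, then*
$$d(\rho x,\rho y)\le C(1+|z(x)-z(y)|)/\Lambda.$$

*Proof.* A loose particle either fills no slot, or has $|t|_w>R+\frac54$, or is within $CW/\Lambda$ slots of an end of a hose with $|t|_w\le R+1/\Lambda$. In each case, up to $S$ further steps within its device do not change its position. Matching loose particles does not change positions either. So if any step is loose, then $\rho x=\rho y$.

Otherwise the particle stays in one device. For a fixed slot, position is a Lipschitz function of $z/\Lambda$, which handles ferries and couriers. In a hose, use (3.3) and freeze $\eta$ at the initial point. The slot number changes by at most
$$C\,\frac W\Lambda|z(x)-z(y)|+C\Bigl(S+\frac{S^2W}{\Lambda^2}\Bigr).$$
Divide by $W\ge\Lambda^{1+\varepsilon}$. ∎

### 3.4. Sites

Subdivide each edge of $\Gamma$ into $\Lambda$ equal parts. We partition $P$ into nonempty *sites*.

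* A courier of $c$ with $|z/\Lambda|_{w_c}\le R$ is alone in a *sheet site* $(c,z,s)$. These sites are indexed by the lattice points of $\Lambda\square_c$.
* Every other particle lies on $\Gamma$. It belongs to the *track site* $(z,p)$, where $p$ is the subdivision vertex nearest to its position along $\Gamma$, with a fixed rule for ties.

Write $|y|$ for the number of particles in a site $y$. Then
$$|(z,h(w))|\ge W/3\ \text{ if }|z/\Lambda|_w\le R+3,\qquad|y|\ge W/(C\Lambda)\ \text{ for every track site }y.\tag{3.4}$$
For the first bound, choose $a$ such that $w'=(\sigma^a)^{-1}w$ satisfies $|z/\Lambda|_{w'}\le R$. The last third of the hose $(w',a)$ is then at $h(w)$. Ferries away from home lie on their owner's hoses. So every track site is met by a hose. Such a site contains an end of the hose or is crossed by it, which gives the second bound.

For a given $p$, the set of $z$ at which a given hose of $w$ meets $(z,p)$ is either empty or a lattice cube about $\Lambda\phi(w)$ of radius at least $R\Lambda$.

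For a wall $\tau$, let $Y_\tau$ consist of the track sites over the two edges of $\Gamma$ at $o_\tau$. Let $Y_c$ consist of the sheet sites of $c$ and all $Y_\tau$ with $\tau\subset c$. We make $Y_c$ a graph in three steps.

*Track edges.* Join $(z,p)$ and $(z',p')$ if $|z-z'|\le1$ and $p,p'$ are equal or adjacent. This graph is constructible. Indeed, by (3.1), for each $p$ the occupied $z$ form a nonempty union of cubes containing $z_c=\Lambda\phi(w_c)$. Take a site whose first coordinate is farthest from that of $z_c$. Moving that coordinate one step towards $z_c$ gives a site adjacent to all its other neighbours. So deleting the site reverses a sequence of moves. Continue, one coordinate at a time, until only a tree over $z_c$ remains. The same argument shows that each $Y_\tau$ is connected.

*Sheet edges.* Join sheet sites whose indices are at distance $1$. The same argument shows that this graph is constructible.

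*Links.* Let $\Sigma_c=\iota_c(\Gamma\cap c)\cup\alpha_c\cup\square_c'$. For $\zeta\in\Sigma_c$, round $\Lambda\zeta$ coordinatewise to $(z,s)$. Join $(c,z,s)$ to $(z,p)$, where $p$ is nearest to $\pi_c(\zeta)$. This track site exists because the hoses of $w_c$ cover $\Gamma\cap c$.

Since $\Sigma_c$ is connected, the links form a ladder, and we add the diagonals needed to build it. The map $(t,s)\mapsto(t,\pi_c(t,s))$ is bi-Lipschitz on each of the boundedly many linear pieces of $\Sigma_c$. So each site has boundedly many links.

Thus $Y_c$ is constructible and has degree at most $C$. Along each edge, $z$ changes by at most $1$ and position by at most $C/\Lambda$.

### 3.5. Three graphs

**A graph on particles.** In each site, choose a representative particle and a path through all the particles starting there. Make these choices independently of $c$. For each edge of $Y_c$, join the two representatives. This gives a constructible graph of bounded degree on the particles of $Y_c$.

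Consider the following connected families of sites:

1. paths in $Y_c$ of length at most a large constant $C$, along which $z$ has diameter at most $1$;
2. for $z'=z\pm e_i$ with $|z/\Lambda|_{w_c}\le R<|z'/\Lambda|_{w_c}$, all sheet sites over $z$ together with $(z,h(w_c))$ and $(z',h(w_c))$.

The families of type 2 are connected through the links on $\square_c'$, and all their sites have position $h(w_c)$. Each site lies in boundedly many families.

Every pair $\{x,\tilde\sigma_ix\}$ lies in one of these families for some $c$. For a hose, follow the longer of its two states and change $z$ once. For a courier entering or leaving the sheet, use type 2. In the other cases the two sites are adjacent.

Apply Lemma 2.1 to the particles of each family. Add the pairs $\{x,\tilde\sigma_ix\}$ that it contains, and a binary graph on its particles. The result is a constructible graph $H_c$ of degree at most $\Theta$. Its edges change $z$ by at most $1$ and position by at most $C/\Lambda$. Call the edges $\{x,\tilde\sigma_ix\}$ *flow edges*.

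**Gates.** The other edges could create shortcuts that violate (c). To prevent this, we allow them only in certain layers, which depend rapidly on position.

There is a map $g:M\to\Xi=\{-S^4,\dots,S^4\}^{r_0}$, with $r_0$ constant, such that
$$|g(p)-g(p')|\le C(1+S\Lambda\,d(p,p'))$$
for all $p,p'$, and
$$S\Lambda\,d(p,p')\le C(1+|g(p)-g(p')|)\quad\text{if }d(p,p')\le S^2/\Lambda.\tag{3.5}$$
To construct it, colour the vertices of $M$ with boundedly many colours so that vertices within distance $10$ have different colours. Let $\theta_i$ be the sum of the barycentric coordinates of colour $i$. The map $(\theta_i)_i$ is uniformly bi-Lipschitz on small balls. Take as coordinates of $g$ the integer parts of $S^4\cos(\Lambda\theta_i/S^3)$ and $S^4\sin(\Lambda\theta_i/S^3)$.

Define a graph $H'_c$ on $V(H_c)\times\Xi$. Within each $\{x\}\times\Xi$, join points at distance $1$. For each edge $xy$ of $H_c$, join $(x,\xi)$ to $(y,\xi')$ whenever $\xi,\xi'\in\Xi_{xy}$ and $|\xi-\xi'|\le1$. Here $\Xi_{xy}=\Xi$ for a flow edge. For any other edge it is the box
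$$\Xi_{xy}=\{\xi\in\Xi:\ |\xi-g(\rho x)|\le C_1S,\ |\xi-g(\rho y)|\le C_1S\}.$$
If $C_1$ is large, the three boxes of any triangle have a common point. So each move in the construction of $H_c$ can be made in one layer and extended by a ladder. Thus $H'_c$ is constructible, with degree at most $\Theta$.

Call the $n$-simplices of the $S\Lambda$-fold edgewise subdivision of $\mathcal C$ *fine*. To a fine simplex $\Delta\subset c$ with barycentre $o$, assign the vertex $\ell(\Delta)=(x,g(o))$ of $H'_c$. Here $x$ is the courier whose index is obtained by rounding $\Lambda\iota_c(o)$, so that $d(\rho x,o)\le C/\Lambda$. The map $\ell$ is at most $\Theta$-to-one.

If $\Delta,\Delta'\subset c$ share a facet, choose a path from $\ell(\Delta)$ to $\ell(\Delta')$ of length at most $C$ that crosses at most one edge of $H_c$.

**Reducing the degree.** Assign a *row* in $[T]$ to each edge of $\bigcup_cH'_c$ and to each fine simplex, regarding $\Delta$ as sitting at $\ell(\Delta)$. Assign a *column* in $[T]$ to each triangle used to build some $H'_c$, and to each chosen path. By greedy colouring, we can take a fixed $T\le\Theta$ such that objects meeting a common vertex never share a row or a column. Put
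$$N'=P\times\Xi\times[T]^2.$$

Define $H''_c$ by replacing each vertex of $H'_c$ by the grid $[T]^2$, with points at distance $1$ joined. Replace each edge by the ladder, with diagonals, between the two copies of its row. For an edge $\{(x,\xi),(\tilde\sigma_ix,\xi)\}$, use the ladder between the two whole grids instead.

Now repeat the construction of $H'_c$. For a move (II), its two old edges and three grids give a path that stays in the column of the move and joins the two copies of the new edge's row. Close this path, adding its chords to $H''_c$, and then add the ladder.

So $H''_c$ is constructible. Each vertex is involved in at most one row ladder, one column path and $2k$ full ladders. Hence **the degree of $H''_c$ is universally bounded**.

### 3.6. The new manifold

Let $\tau=c\cap c'$ be a wall. The markers over $Y_\tau$ span a connected subgraph $H''_\tau$ common to $H''_c$ and $H''_{c'}$. Take one copy of a fixed triangulated $n$-ball for each of its vertices. Glue the copies along disjoint boundary facets in the pattern of a spanning tree. This gives a ball $D_\tau$ of universally bounded degree. *Label* each of its $n$-simplices by the corresponding marker.

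Choose a fine facet $\tau_0\subset\tau$ containing $o_\tau$. Glue one copy of $D_\tau$ to $c$ and another to $c'$, both along $\tau_0$ and in the same way. Use a boundary facet of $D_\tau$ whose label lies over $(x,g(o_\tau))$, where $x$ represents the track site $(z,o_\tau)$ and $z$ is obtained by rounding $\Lambda\Phi(o_\tau)$.

Each chamber, with its fine triangulation and its copies of the $D_\tau$, becomes a ball $B_c$. Its boundary is the union of the $(n-1)$-balls
$$\tau'=(\tau\cup\partial D_\tau)\setminus\operatorname{int}\tau_0 .$$
Label a fine simplex $\Delta$ by the first point of its row in the grid over $\ell(\Delta)$.

Consider the $n$-simplices of $B_c$ that avoid the $(n-2)$-skeleton of $c$. Let $G_c$ be the component of their dual graph containing the centre of $c$. It contains the $D_\tau$, and every simplex of $B_c$ is within a universal distance of it.

Starting from $G_c$, we build a graph that contains $H''_c$ and a *rung* from each vertex of $G_c$ to its label.

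1. Add one rung at a fine simplex, and build $H''_c$ from its endpoint.
2. Add the rungs of the other fine simplices in $G_c$, one neighbour at a time. To pass from $\Delta$ to $\Delta'$, close the path from $\Delta'$ through $\Delta$ and its label that follows the row of $\Delta$, then the chosen path in its own column, then the row of $\Delta'$.
3. For each $\tau$, add the first rung of $D_\tau$ by closing one path, which passes through the link at $\iota_c(o_\tau)$ in the layer $g(o_\tau)$. Add the other rungs of $D_\tau$ as a ladder.

All degrees remain universally bounded. Lemma 2.2 gives a ball $B'_c$ with the same boundary as $B_c$. Star any interior simplex that has all its vertices in one $\tau'$, so that the next gluing yields a simplicial complex. No $n$-simplex touching the $(n-2)$-skeleton of $c$ has been changed.

Glue the balls $B'_c$ along the $\tau'$ to obtain $M'$. This is a complex of PL balls isomorphic to $\mathcal C$, so it is a PL manifold.

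**Verification of (S1).** Choose $D$ at least as large as the universal bound on the number of $n$-simplices at a vertex of one $B'_c$, or of one edgewise subdivided simplex. Consider a new $i$-simplex whose smallest containing cell has dimension $l$. If $l>i$, it lies in at most $D\cdot D^{n-l}\le D^{n-i}$ top simplices. If $l=i$, tidiness gives at most $D^{n-i}$. This applies first from $M$ to $\mathcal C$, and then from $\mathcal C$ to $M'$.

**Verification of (S2)–(S4).** Put $\phi'=z$, and let $\sigma'_i$ act as $\tilde\sigma_i$ on the factor $P$. Locate each marker, using Lemma 2.2, in some $B'_c$ whose graph contains it. Its different copies are at universally bounded distance, because they are connected through the balls $D_\tau$.

Call a pair of markers an *elementary step* if it changes $z$ by at most $2$, $\xi$ by at most $C$, and position by at most $C/\Lambda$, and if it is of one of two kinds:

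* *free*: the two particles are equal or joined by a flow edge;
* *gated*: both ends satisfy $|\xi-g(\rho)|\le CS$.

Every edge constructed above gives an elementary step once simplices are replaced by their labels. So does every pair of intersecting fine simplices, even in different chambers, since $\Phi$ is Lipschitz. The two copies of $D_\tau$ have the same labels. Lemma 2.2 therefore gives a constant $A_0(n,k,D)$ such that
$$\text{any }x,y\in N'\text{ are joined by at most }A_0(1+d'(x,y))\text{ elementary steps.}\tag{3.6}$$
This proves (S3). Lemma 2.2 also gives (S2), and it bounds the distance in $M'$ between markers adjacent in some $H''_c$. In particular it gives (S4).

These bounds depend only on $n,k,D$. We choose $A$ to exceed all of them. For an initial stage, take the maximal abelian cover of a triangulated connected sum of $k$ copies of $S^1\times S^{n-1}$, with one orbit of the deck group $\mathbb Z^k$ as $N$. We choose $D$, and then $A$, large enough for this stage too.

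**Proof of (a).** The *carrier* of a simplex of $M'$ is the smallest cell containing it. Let $f$ send the barycentre of each simplex to the barycentre of the simplex of $\mathcal C$ corresponding to its carrier, and extend simplicially. This map is proper and $C(n)/q$-Lipschitz. Choose $q$ so that it is $\frac12$-Lipschitz.

Let $I_\tau$ be the order complex of the simplices with carrier $\tau$. It is a deformation retract of the open cell, so it is contractible. Consider a point in the open simplex given by a chain of cells $\tau_0<\dots<\tau_l$. Its fibre consists of the tuples $(x_0,\dots,x_l)\in\prod I_{\tau_i}$ whose supports together form a chain.

Forget $x_l$. Each fibre of this PL projection is the order complex of the interior simplices in the link of a boundary simplex of the ball $\tau_l$. That link is a ball, so the fibre is nonempty and contractible. Smale's Vietoris theorem [Sm] and induction on $l$ show that the fibres of $f$ are nonempty and contractible.

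**Proof of (b).** Let $\operatorname{par}$ send each new marker to the marker of which its owner is a copy. Each owner has exactly $K(2R+5)^kW\Lambda^k$ particles. The two estimates in (b) are immediate from the construction.

**Proof of (c).** By (3.6), each jump from $x_{r-1}$ to $x_r$ consists of at most $Cb\le S$ elementary steps. Call the jump gated if one of its steps is not free. For an ungated jump, Lemma 3.2 bounds the change of position by $C(1+|\phi'(x_r)-\phi'(x_{r-1})|)/\Lambda$.

Consider a block of at most $S$ consecutive jumps. Across it, $\xi$ varies by at most $CbS$, and position varies by at most $CbS/\Lambda\le S^2/\Lambda$. At the start of the first gated jump and at the end of the last, we have $|\xi-g(\rho)|\le CbS$. So the values of $g(\rho)$ at these two markers differ by at most $CbS$. By (3.5), their positions differ by at most $Cb/\Lambda$.

There are at most $l/S+1$ blocks. These extra terms therefore total at most $Cb(l/S+1)/\Lambda$, which is at most $C(l/\Lambda+1)$ once $S\ge b$. Every position is within $C$ of the parent marker. This proves (c) and completes the proof of Proposition 3.1. ∎

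## 4. Proof of Theorem A

Iterate Proposition 3.1 to get stages $(M_j,N_j,\phi_j)$, $j\ge0$, with metrics $d_j$. The parameter $b$ will be a large constant, and $\Lambda$ is chosen after it. We write $C_\Lambda$ for constants that may depend on $\Lambda$.

At each step, take $W$ to be $\Lambda^Q/\kappa$ rounded up or down. Choose the roundings so that the number of descendants in $N_j$ of a marker of $N_0$ stays within a factor $2$ of $\Lambda^{Qj}$.

Let $X$ be the inverse limit of the $M_j$. Write $x_j$ for the image in $M_j$ of a point of $X$ or of a later stage. For $\omega\in N_J$, let $\omega^{(j)}\in N_j$ be its ancestor. Summing geometric series in (a) and (b) gives
$$d_j(\omega_j,\omega^{(j)})\le C,\qquad|\Lambda^{j-J}\phi_J(\omega)-\phi_j(\omega^{(j)})|\le C.\tag{4.1}$$

### 4.1. There are no shortcuts

**Lemma 4.1.** *There is a constant $B$, independent of $b$ and $\Lambda$ provided $b$ is large, such that for $j\le J$ and $x,y\in M_J$,*
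$$d_j(x_j,y_j)\le B\bigl(1+\Lambda^{j-J}d_J(x,y)\bigr).$$

*Proof.* It suffices to show that $d_J(x,y)\le\Lambda^{J-j}$ implies $d_j(x_j,y_j)\le B$. We use downward induction on $j$.

Cut a geodesic from $x$ to $y$ into $\Lambda$ equal parts. Choose markers near the division points and take their ancestors in $N_{j+1}$. By induction and (4.1), consecutive ancestors are within $B+C$ of each other. By (S3) and (4.1), their values of $\phi_{j+1}$ differ by at most a constant that does not involve $B$.

If $b\ge B+C$, property (c) now bounds $d_j(x_j,y_j)$ by a constant that does not involve $B$ or $b$. Take $B\ge1$ to be at least that constant. ∎

### 4.2. A discrete Poincaré inequality

Fix $J$ and $u:N_J\to\mathbb R$. Let $n_j$ be the number of descendants in $N_J$ of a marker of $N_j$. Given functions $u_j:N_j\to\mathbb R$ with $u_J=u$, define for $x\in N_j$
$$E_j(x)=n_j\sum_{y\in N_j:\,d_j(x,y)\le4A}|u_j(x)-u_j(y)|,\qquad O_j(x)=\sum_{\omega^{(j)}=x}|u(\omega)-u_j(x)|.$$
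For $U\subset M_j$, let $E_j(U)$ and $O_j(U)$ be the sums over the markers in $U$.

**Lemma 4.2.** *The $u_j$ can be chosen so that*
$$E_j(U)+\Lambda^{-1/2}O_j(U)\le C\Lambda^{J-j}E_J(U^+),$$
*where $U^+\subset M_J$ is the preimage of the $C$-neighbourhood of $U$.*

*Proof.* Suppose $u_{j+1}$ has been chosen, and fix $x\in N_j$. Let $E',O',G$ be the values of $E_{j+1},O_{j+1},E_J$ on the preimages of $B(x,C)$. We will define $u_j$ so that
$$E_j(x)\le C\Lambda^{J-j}G+CO'+\Theta E',\qquad O_j(x)\le O'+\Lambda\Theta E'.\tag{4.2}$$

This suffices. Put $\mathcal F_j=E_j+\Lambda^{-1/2}O_j$. Summing (4.2) over $x$ gives
$$\mathcal F_j\le C\Lambda^{J-j}E_J+\Theta\Lambda^{1/2}\mathcal F_{j+1},$$
where the right side is evaluated over a $C$-neighbourhood. We have $\Theta\Lambda^{1/2}\le\Lambda/2$ and $\mathcal F_J=E_J$, so iteration proves the lemma. The neighbourhoods remain bounded because the bonding maps are $\frac12$-Lipschitz.

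*Site averages.* Use the notation of Section 3 for the step from $j$ to $j+1$. Let $n'$ be the number of elements of $N_J$ descending from one particle, so that $n_j\asymp n'W\Lambda^k$. Let $v(a)$ and $v_y$ be the means of $u_{j+1}$ over the markers above a particle $a$ and above a site $y$. Let $y(a)$ and $y(\omega)$ denote the corresponding sites.

The at most $\Theta$ markers above a particle span a connected subgraph of $H''_c$, and each edge of $H_c$ has a copy in $H''_c$. Together with (2.1), this gives the following bounds for sums taken near $x$:
$$\sum_{aa'\in H_c}|v(a)-v(a')|+\sum_a|v(a)-v_{y(a)}|+\sum_{y\sim y'}\min(|y|,|y'|)\,|v_y-v_{y'}|\le\frac{\Theta E'}{n'},\tag{4.3}$$
$$\sum_\omega|u(\omega)-v_{y(\omega)}|\le O'+\Theta E'.\tag{4.4}$$

*Definition of $u_j$.* For now consider only $t$ with $|t-\phi_j(x)|\le R/2$, and positions within $10C_0$ of $x$. By (3.1), all hoses there are fully extended, and all ferries are at the fraction $\lambda(t_1)$ of their edges.

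For an edge of $\Gamma$, let $\beta(t)$ be the position of its ferries, and put $y_\beta(z)=(z,\beta(z/\Lambda))$. These sites have at least $W$ particles, and neighbouring values of $z$ give adjacent sites.

Let $\delta$ be a small constant power of $2$, fixed below. Let $V(\beta,t)$ be the mean of $v_{y_\beta(z)}$ over $|z/\Lambda-t|\le\delta/4$. Define
$$u_j(x)=V(\beta_x,t_x),$$
where $t_x\in6\mathbb Z^k$ is nearest to $\phi_j(x)$, and $\beta_x$ belongs to an edge in a chamber containing $x$.

*Safe steps.* Let $t'=t\pm he_i$, where $0<h\le2\delta$ is a constant and $h\Lambda$ is an integer. For $\omega$ descending from $y_\beta(z)$, put
$$\omega^*=\sigma_i^{\pm h\Lambda^{J-j}}\omega,$$
using the permutation of $N_J$. By (4.1), the particle of $\omega^*$ lies over some $z^*$ within $C$ of $z\pm h\Lambda e_i$. By Lemma 4.1 and (3.6), its position is within $C_2h$ of $\beta(z^*/\Lambda)$. These constants do not depend on $\delta$ or $h$.

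Call the step *safe* if, whenever $|t''-t'|\le\delta/2$, the only home or ferry position at $t''$ within $C_2h$ of $\beta(t'')$ is $\beta(t'')$ itself. We claim that a safe step satisfies
$$n_j|V(\beta,t)-V(\beta,t')|\le C\Lambda^{J-j}G+CO'+\Theta E'.\tag{4.5}$$

Fix $z$. A possible destination particle that is neither at a home nor on a ferry is a courier or lies in the middle third of a hose. There are at most $ChW+o(W)$ such particles. This is at most $W/2$ if $\delta$ is small.

The map $\omega\mapsto\omega^*$ is injective. So at least $n'W/2$ descendants of $y_\beta(z)$ satisfy $y(\omega^*)=y_\beta(z^*)$. For each of them, compare in turn
$$v_{y_\beta(z)},\quad u(\omega),\quad u(\omega^*),\quad v_{y_\beta(z^*)},\quad v_{y_\beta(z\pm h\Lambda e_i)}.$$
Sum over these $\omega$ and over $z$. The first and third differences are controlled by (4.4). The fourth is controlled by (4.3), along boundedly many sites of size at least $W$. The second contributes at most $\Lambda^{J-j}G$, because each edge of a $\sigma_i$-orbit is used at most $\Lambda^{J-j}$ times. This proves (4.5).

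*The bound on $E_j$.* There are two kinds of safe step.

* If $\lambda$ is constant on $[t_1'-\delta,t_1'+\delta]$, then all homes and ferries are at vertices of $\Gamma$. Every step with $h\le2\delta$ is then safe, provided $\delta$ is small.
* If $\delta\le\lambda(t'_1)\le1-\delta$, then distinct homes and ferry positions are $\delta/C$-separated. Steps of a sufficiently small constant dyadic length are then safe.

We can cross a corner of $\lambda$ by one step of length $2\delta$, directed from the slope to the flat part. The conclusion (4.5) is symmetric in $t,t'$. So we can follow any ferry in the direction $\pm e_1$, using boundedly many steps per unit time.

In the middle of a flat part of $\lambda$, we can also move in the other coordinate directions. There we can switch between ferries at the same vertex as well, since their values of $V$ coincide.

If $d_j(x,y)\le4A$, boundedly many such operations lead from $(\beta_x,t_x)$ to $(\beta_y,t_y)$ within the allowed region. This proves the first inequality of (4.2).

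*The bound on $O_j$.* By (4.4) and (4.3), it is enough to bound $n'\sum_a|v(a)-u_j(x)|$ by $\Lambda\Theta E'$, where $a$ runs over the particles of one owner $w$ that is a copy of $x$.

First compare each particle over $z$ with the site $(z,h(w))$.

* A particle in a track site follows a hose of $w$, with $z$ fixed. Each pair of adjacent sites is used at most $CW$ times, and both sites have size at least $W/(C\Lambda)$.
* A particle in a sheet site follows $\tilde\sigma_1$ until it leaves the sheet. It then returns through the sites $(z',h(w))$. Each flow edge and each exit particle is used at most $C\Lambda$ times. Each pair of adjacent home sites is used at most $C\Lambda^{m+1}\le\Lambda W$ times.

Next compare the sites $(z,h(w))$ with their mean over $|z/\Lambda-t_x|\le\delta/4$. For this use the Poincaré inequality in the lattice cube $|z/\Lambda|_w\le R+3$, whose constant is $C\Lambda$. Finally, for $z$ in the small cube, move along $\Gamma$ from $h(w)$ to $\beta_x(t_x)$.

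By (3.4) and (4.3), each comparison costs at most $\Lambda\Theta E'$. This proves (4.2). ∎

### 4.3. The limit metric

Apply Lemma 4.2 to a $1$-Lipschitz function $u$ on $M_J$. It gives $|u_j(x)-u_j(y)|\le C\Lambda^{J-j}$ when $d_j(x,y)\le4A$. It also bounds the mean of $|u-u_j(x)|$ over the descendants of $x$ by $C_\Lambda\Lambda^{J-j}$. Comparing parents with children and telescoping, we get
$$|u(\omega)-u_j(\omega^{(j)})|\le C_\Lambda\Lambda^{J-j}.$$
Taking $u$ to be a distance function yields
$$d_J(x,y)\le\Lambda^{J-j}\bigl(Cd_j(x_j,y_j)+C_\Lambda\bigr).$$

By Arzelà–Ascoli, a subsequence of the functions $\Lambda^{-J}d_J(x_J,y_J)$ converges locally uniformly on $X\times X$. The limit $d$ satisfies
$$B^{-1}d_j(x_j,y_j)-1\le\Lambda^jd(x,y)\le Cd_j(x_j,y_j)+C_\Lambda.\tag{4.6}$$
We also have $d_{j+1}(x_{j+1},y_{j+1})\ge2d_j(x_j,y_j)$. Hence $d$ is a proper metric that induces the inverse limit topology. Limits of midpoints are midpoints, so $d$ is geodesic.

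Regard each marker as a point of $X$ by choosing any point above its location. By (4.1) and (S3), the maps $\Lambda^{-J}\phi_J$ converge to a Lipschitz map $\phi:X\to\mathbb R^k$. The space $X$ has the following properties.

**(P1)** For $C_\Lambda\Lambda^{-J}\le r\le1$, each $r$-ball contains $(r\Lambda^J)^Q$ markers of $N_J$, up to a factor $C_\Lambda$. This follows from (S2), (4.1) and (4.6).

**(P2)** For these $r$ and every $u:N_J\to\mathbb R$, Lemma 4.2 gives
$$\inf_{a\in\mathbb R}\sum_{\omega\in B(x,r)}|u(\omega)-a|\le C_\Lambda r\Lambda^J\sum_{\omega\in B(x,C_\Lambda r)}\ \sum_{d(\omega,\omega')\le C_\Lambda\Lambda^{-J}}|u(\omega)-u(\omega')|.$$

**(P3)** Through every point, for each $i$, there is an $A$-Lipschitz curve $\gamma:\mathbb R\to X$ with $\phi(\gamma(t))=\phi(\gamma(0))+te_i$. It is a limit of orbits of $\sigma_i$.

**(P4)** There is a constant $C_3$ such that every chain $x^0,\dots,x^l$ with steps at most $3C_3\Lambda^{-j-1}$ satisfies
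$$d(x^0,x^l)\le C_\Lambda\Lambda^{-j}+C_3\sum_r\bigl(\Lambda^{-j-1}+|\phi(x^r)-\phi(x^{r-1})|\bigr).$$

To prove (P4), choose nearby markers of $N_{j+1}$, apply (c), and use the upper bound in (4.6). The resulting constant $C_3$ is independent of $b$ and $\Lambda$. The hypothesis of (c) holds if $b\ge B(1+3C_3)+2A$. We now fix $b$ large enough for this and for Lemma 4.1, and then fix $\Lambda$.

### 4.4. Weak tangents

Let $Z$ be any weak tangent of $X$; these exist by (P1). We show that $Z$ has the properties in Theorem A. This is enough, because limits of rescalings of $Z$ are again weak tangents of $X$.

After multiplying the metric of $Z$ by a constant, we may assume that the rescaling factors are powers $\Lambda^{j_l}$. Pass to a subsequence along which the nets, counted with multiplicity, and the rescaled maps $\phi$ converge. Then $Z$ is proper and geodesic. It satisfies (P1)–(P4) at all scales, with larger values of $C_\Lambda$ and a strict step bound in (P4).

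*Measure and Poincaré inequality.* By (P1), a weak limit of the normalized counting measures on the nets is Ahlfors $Q$-regular. In a geodesic space, a continuous upper gradient bounds the limit of the local Lipschitz constants of a function. So letting $J\to\infty$ in (P2) gives the $(1,1)$-Poincaré inequality for Lipschitz functions and their continuous upper gradients. In a complete doubling space this implies the full inequality [Ke, Theorem 2].

*Analytic dimension.* By (P3), no nonzero linear combination of the coordinates of $\phi$ has zero pointwise Lipschitz constant at any point. So $d\phi$ has rank $k$ almost everywhere, and every chart has dimension at least $k$.

Cut a rectifiable curve $\gamma$ into arcs of length $2C_3\Lambda^{-j-1}$ and one shorter arc. Apply (P4) and let $j\to\infty$. The distance between the ends of $\gamma$ is at most $\frac12\operatorname{len}\gamma+C_3\operatorname{len}(\phi\circ\gamma)$. Applying this to the subarcs of a partition gives
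$$\operatorname{len}\gamma\le2C_3\operatorname{len}(\phi\circ\gamma).\tag{4.7}$$

Suppose a chart $(U,\chi)$ has dimension greater than $k$, so that $d\phi$ has a kernel there. Given $\epsilon>0$, there are a subset of positive measure and a fixed open cone of vectors on which $|d\phi(v)|\le\epsilon|v|$. By Bate's theorem [Ba, Theorem 9.5], this subset contains a curve fragment $\gamma$ of positive length for which $(\chi\circ\gamma)'$ is nonzero and lies in the cone almost everywhere.

Fill the gaps of $\gamma$ by geodesics, as in [EL, §7]. For small $\epsilon$, this contradicts the differentiated form of (4.7). So every chart has dimension $k$.

*Topology.* By (S1), (a) and (4.6), each bounded piece of the tower involving boundedly many levels has finitely many possible combinatorial types. So a subsequence of the pointed towers $(M_{j_l+i})_i$ stabilizes on bounded pieces. The limit is a tower $(M^*_i)_{i\in\mathbb Z}$ of PL manifolds whose maps satisfy (a). The projections from $X$ are equicontinuous and subconverge to surjections $Z\to M_i^*$ satisfying (4.6). It follows that $Z$ is homeomorphic to the inverse limit of this tower.

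We use three classical theorems.

1. A proper cell-like map between $n$-manifolds is a limit of homeomorphisms. See [Si], which for $n=3$ needs the Poincaré conjecture proved by Perelman, and [Qu] for $n=4$.
2. The inverse limit of a sequence of self-maps of a compact metric space, each a uniform limit of homeomorphisms, is homeomorphic to that space [Br1].
3. An increasing union of open $n$-cells is an open $n$-cell [Br2].

Our bonding maps are cell-like, since their fibres are contractible compact polyhedra. Let $U\cong\mathbb R^n$ be an open vertex star in $M_i^*$. By the first theorem, its preimage at every later level is homeomorphic to $\mathbb R^n$. Apply the first two theorems to the one-point compactifications. They show that the preimage of $U$ in $Z$ is also homeomorphic to $\mathbb R^n$.

Every sufficiently small subset of $M_i^*$ lies in an open vertex star. So, by (4.6) and the contraction of the bonding maps, every ball of radius $r$ in $Z$ lies in an open $n$-cell of diameter at most $C_\Lambda r$. Thus $Z$ is LLC, and the third theorem gives $Z\cong\mathbb R^n$. This proves Theorem A. ∎

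## 5. Proof of Theorem D

Repeat the construction with $m=1$, taking $M$ to be a connected graph of degree at most $D$. Let $\Gamma$ be its barycentric subdivision. Vertices of $M$ play the role of the $o_\tau$, and midpoints of edges play the role of the $o_c$. Each owner has one ferry for each edge at its home, and its hoses cover all these edges. Increase $K$ accordingly. Start from the standard Cayley graph of $\mathbb Z^k$.

Omit the couriers, the fine simplices and the surgery. Form the three graphs of §3.5 from all the track sites at once. Constructibility is no longer needed, so omit the chords attached to triangles in the third graph.

Let $M'$ be this third graph. Its degree is universally bounded. Let $f$ be the position map, extended over edges by shortest paths. It is proper, surjective and $C/\Lambda$-Lipschitz.

The proofs of (b), (c) and all of Section 4 except the topology apply unchanged. So any weak tangent $Z$ is $Q$-regular, satisfies the $(1,1)$-Poincaré inequality, and has analytic dimension $k$. It also has maps to graphs $M_i^*$, $i\in\mathbb Z$, that satisfy (4.6) and are related by $\frac12$-Lipschitz bonding maps.

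Every graph has a cover by sets of diameter at most $1$ such that each set of diameter less than $\frac1{10}$ meets at most two members. Pull these covers back to $Z$. For every $r>0$ we obtain a cover by sets of diameter at most $C_\Lambda r$ such that each set of diameter at most $r$ meets at most two members. So $Z$ has Assouad–Nagata dimension at most $1$. Equality holds because $Z$ contains arcs. ∎

## 6. Proofs of Theorem B and Corollary C

We use the blow-up theorem of Cheeger, Kleiner and Schioppa [CKS]. At almost every point of a $k$-dimensional chart, each measured tangent $(Z,\nu)$ has a map $\phi:Z\to\mathbb R^k$ with two properties, for a suitable norm on $\mathbb R^k$.

* The map is a *metric submersion*. That is, it is $1$-Lipschitz, and for all $y\in Z$ and $z\in\mathbb R^k$ some point of $\phi^{-1}(z)$ is at distance $\|\phi(y)-z\|$ from $y$.
* For each unit vector $v$, the measure $\nu$ is a superposition of arclength measures on unit-speed geodesic lines $\gamma$ with $(\phi\circ\gamma)'=v$.

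In our case $\nu$ is Ahlfors $Q$-regular.

**Step 1: the fibres are totally disconnected.** Sliding along the lines shows that, for Borel $E\subset\mathbb R^k$ and $\|v\|\le1$,
$$\nu\bigl(\phi^{-1}(E)\cap B(y,R)\bigr)\le\nu\bigl(\phi^{-1}(E+v)\cap B(y,R+1)\bigr).$$
Averaging over $v$ bounds the left side by $C_R\mathcal L^k(E)$.

Take $E$ to be a ball of radius $r$. It follows that an $r$-separated subset of a bounded part of a fibre has $O(r^{k-Q})=o(1/r)$ points. So no fibre contains a nondegenerate connected set. Hurewicz's theorem on maps with zero-dimensional fibres, applied to compact subsets, gives $\dim Z\le k$.

**Step 2: a transfer map.** Call $(U,V)$ a *normal pair* if $V\subset\mathbb R^k$ is an open ball and $U$ is a nonempty bounded subset of $\phi^{-1}(V)$ that is open and closed in it. By Step 1, each point of $Z$ has arbitrarily small such neighbourhoods $U$. The map $\phi:U\to V$ is proper.

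One of our lines that meets $U$ stays in $U$ as long as its image stays in $V$. So $\phi_*(\nu|_U)$ has zero distributional derivative on $V$. Hence
$$\phi_*(\nu|_U)=\mathfrak m(U)\,\mathcal L^k|_V,\qquad\mathfrak m(U)>0.$$
Apply this to smaller normal pairs. For every locally constant function $h$ on the preimage in $U$ of an open set, the density of $\phi_*(h\nu)$ is locally constant. This defines a morphism of sheaves
$$\operatorname{tr}:\phi_*\mathbb R_U\to\mathbb R_V,\qquad\operatorname{tr}(1)=\mathfrak m(U).$$

The fibres are compact and zero-dimensional, so $H^*_c(U;\mathbb R)=H^*_c(V;\phi_*\mathbb R_U)$; see [Bre]. Thus the trace gives a linear map
$$I_U:H^k_c(U;\mathbb R)\to H^k_c(V;\mathbb R)=\mathbb R.$$
It sends the pullback of the generator to $\mathfrak m(U)\ne0$. So $H_c^k(U;\mathbb R)\ne0$, and $\dim Z=k$.

**Step 3: the manifold case.** Suppose $Z$ is a manifold, necessarily of dimension $k$. Fix a normal pair $(U_0,V_0)$ with $U_0$ connected and oriented. Let $\theta$ be the value of $I_{U_0}$ on the integral generator of $H_c^k(U_0)$.

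The trace commutes with extension by zero. So every normal pair $(U,V)$ inside $(U_0,V_0)$ satisfies
$$\mathfrak m(U)=\theta\,\deg(\phi|_U).$$
The degree is an integer and $\mathfrak m(U)>0$, so $\mathfrak m(U)\ge|\theta|>0$. Distinct points of a fibre have disjoint normal neighbourhoods over a common ball. Hence each fibre in $U_0$ has at most $\mathfrak m(U_0)/|\theta|$ points.

The map $\phi$ is open, so it is injective near each point of a fibre in $U_0$ of maximal cardinality. A locally injective metric submersion is a local isometry. So an open subset of $Z$ has Hausdorff dimension $k$, and $Q=k$. This proves Theorem B. ∎

*Proof of Corollary C.* Existence follows from Euclidean space and Theorem A. Conversely, $Q\ge n$ because Hausdorff dimension is at least topological dimension.

If $Q=n$, the space is a complete, oriented, Ahlfors $n$-regular LLC $n$-manifold. It is therefore $n$-rectifiable [Da, Theorem 1.13], and $k=n$.

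If $Q>n$, Theorem B rules out $Q<k+1$. The case $Q=k+1$ was excluded, so $Q>\max(n,k+1)$. ∎
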